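\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title[Kuiper's theorem in high dimensions]{On locally conformally flat manifolds with fundamental group of bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kuiper's theorem, in high dimensions, from the trivial group to all groups of bounded cohomological dimension. If the fundamental group of a closed locally conformally flat $n$-manifold has virtual cohomological dimension at most $d$, and $n$ is large in terms of $d$, then the developing map is injective and the holonomy group is convex cocompact. We assume nothing about the curvature or the discreteness of the holonomy. As a consequence, a torsion-free fundamental group of this kind determines the total $Q$-curvature, and determines the manifold up to finitely many diffeomorphism types.
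\end{abstract}
\maketitle

\section{Introduction}

On a manifold of even dimension $n$, Branson's $Q$-curvature \cite{Br} plays the role of the Gaussian curvature. For a closed locally conformally flat manifold, the Gauss-Bonnet-Chern formula becomes
\begin{equation}\label{GBC}
\int_M Q_g\,dv_g=c_n\,\chi(M),
\end{equation}
where $c_n$ is the total $Q$-curvature of the round hemisphere; see \cite{BGP}. Chang, Qing and Yang \cite{CQY1,CQY2} studied this integral on complete manifolds with conformally flat simple ends, that is, ends conformal to the exterior of a Euclidean ball. Lu and Wang \cite{LW} proved that it belongs to $2c_n\mathbb Z$ when $Q_g$ is integrable, the ends are normal, and $M$ is a hypersurface of $\mathbb R^{n+1}$ with second fundamental form in $L^n$.

These results belong to a program of carrying the global theory of surfaces over to locally conformally flat manifolds. At the center of that theory is the uniformization theorem: the universal cover of a surface is conformal to a domain in the sphere. Moreover, the fundamental group of a closed surface determines both the surface and its total curvature. In this paper we ask to what extent these facts survive in higher dimensions.

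Let $M^n$ be closed, connected and locally conformally flat, with $n\ge3$. There is a conformal immersion $\dev\colon\widetilde M\to\Sph^n$, called the developing map. It is equivariant under the holonomy representation $\rho$ of $\pi_1(M)$ in the M\"obius group. Kuiper \cite{Ku} proved that $\dev$ is a diffeomorphism if $M$ is simply connected. Goldman \cite{Go} treated virtually nilpotent holonomy, and Kamishima \cite{Kam} treated developing maps which are not surjective. Schoen and Yau \cite{SY} proved that $\dev$ is injective if the scalar curvature is positive. In general $\dev$ is not injective and the holonomy group is not discrete. The topology can also be very complicated: by a theorem of Kapovich \cite{Ka1}, every closed spin $4$-manifold is a connected summand of a closed locally conformally flat manifold.

Our main result says that in high dimensions, uniformization can fail only if the fundamental group itself has large dimension.

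\begin{theorem}\label{main}
For every $d$ there is an integer $n_0(d)$ with the following property. Let $(M^n,g)$ be a closed connected locally conformally flat manifold with $n\ge n_0(d)$. Suppose that either $\pi_1(M)$ or the holonomy group has virtual cohomological dimension at most $d$. Then the developing map is injective, $\rho$ is an isomorphism onto a convex cocompact group $\Gamma$, and $M$ is conformally equivalent to $\Omega(\Gamma)/\Gamma$.
\end{theorem}

\begin{definition}
A group has \emph{virtual cohomological dimension at most $d$} if it has a subgroup $\Gamma$ of finite index with $\cd\Gamma\le d$, where $\cd$ is the cohomological dimension over $\mathbb Z$. For a discrete M\"obius group $\Gamma$, we write $\Omega(\Gamma)\subset\Sph^n$ for the domain of discontinuity. The group is \emph{convex cocompact} if $(\HH^{n+1}\cup\Omega(\Gamma))/\Gamma$ is compact.
\end{definition}

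\begin{remark}
Some relation between $n$ and $d$ is necessary. Let $N^d$ be a closed hyperbolic manifold, and let $\Sph^1$ have length $2\pi$. Then $N\times\Sph^1$ is locally conformally flat with holonomy group $\pi_1(N)$, and its developing map is an infinite cyclic covering of $\Sph^{d+1}\setminus\Sph^{d-1}$. Hence $n_0(d)\ge d+2$ for $d\ge2$. Our proof gives no reasonable upper bound for $n_0(d)$.
\end{remark}

Theorem \ref{main} has the following consequences for the topology and the total $Q$-curvature.

\begin{theorem}\label{second}
Let $\Gamma$ be a group with $\cd\Gamma\le d$, and let $n\ge n_0(d)$. Let $(M^n,g)$ be a closed connected locally conformally flat manifold with fundamental group $\Gamma$.
\begin{enumerate}
\item The group $\Gamma$ is word hyperbolic.
\item The manifold $M$ is one of finitely many smooth manifolds, which depend only on $\Gamma$ and $n$. If $\Gamma$ is free, then $M$ is a connected sum of $\Sph^{n-1}$-bundles over the circle.
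\item If $n$ is even, then
$$\int_M Q_g\,dv_g=2c_n\,\chi(\Gamma).$$
\end{enumerate}
\end{theorem}

\begin{remark}
A complete locally conformally flat manifold with $\ell$ conformally flat simple ends is compactified by adding $\ell$ points, and this does not change the fundamental group. Both theorems therefore apply to the compactifications of such manifolds. For example, if each end is Euclidean outside a compact set, then closing it up adds $2c_n$ to the integral, so that $\int_MQ_g\,dv_g=2c_n(\chi(\Gamma)-\ell)$.
\end{remark}

We now describe the proof. Following Kulkarni and Pinkall \cite{KP}, we regard $M$ as the boundary at infinity of an incomplete hyperbolic manifold, and we try to fill in the missing interior. We do this one layer at a time, by taking majority votes among local inverses of the developing map. The idea comes from the self-correction argument of Blum, Luby and Rubinfeld \cite{BLR}; see also the near coverings of Dinur and Meshulam \cite{DM}. The process succeeds because of an isoperimetric inequality, Proposition \ref{gap}, which holds for incomplete hyperbolic manifolds with arbitrary holonomy. Its predecessors are the spectral gaps of Phillips and Sarnak \cite{PS} for classical Schottky groups and of Bowen \cite{Bo} for discrete groups with vanishing middle $L^2$-Betti number. We prove it by placing a high dimensional building at random in the manifold. If the inequality failed, enough of the building would fit to force the dimension of the group to be large.

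\section{On partial buildings}

Fix $k\ge2$. By Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}, there is a finite flag complex $L$ of dimension $k-1$ which has no induced $4$-cycle and satisfies $H_{k-1}(L;\FF)\ne0$. Let $I$ be its vertex set. A \emph{clique} is a set $T\subset I$, possibly empty, of pairwise adjacent vertices. Thus $|T|\le k$.

For $q\ge2$, let $\Lambda$ be the free product of groups $G_s=\mathbb Z/q$, $s\in I$, modulo the relations $[G_s,G_t]=1$ for adjacent $s,t$. For a clique $T$, put $G_T=\prod_{s\in T}G_s$. We use the following standard facts \cite{Gr,Da}. A nontrivial element of $G_s$ is a letter of type $s$. A word is reduced if no two letters of the same type can be brought together by interchanging letters of adjacent types. Every $\gamma\in\Lambda$ has a reduced word, unique up to these interchanges, and $|\gamma|$ denotes its length. The types of the possible last letters form a clique $T(\gamma)$. Each left coset of $G_T$ has a unique shortest element $\gamma_0$, and $|\gamma_0h|=|\gamma_0|+|h|$ for $h\in G_T$. The group $\Lambda$ is residually finite.

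Let $K$ be the order complex of the set of cliques. It is the cone, with apex $\emptyset$, over the barycentric subdivision of $L$. Let $K_s$ be the subcomplex spanned by the cliques containing $s$. The building $\mathcal B$ is obtained from $\Lambda\times K$ by identifying $(\gamma,x)$ with $(\gamma h,x)$ for $h\in G_s$ and $x\in K_s$. It is a $k$-dimensional $\mathrm{CAT}(0)$ complex on which $\Lambda$ acts properly and cocompactly \cite[Chapter 18]{Da}.

\begin{definition}
A \emph{partial building} is a set $A$ with a map $\lambda\colon A\to\Lambda$ and, for each clique $T$, a partition of $A$ into \emph{$T$-residues}. We require that $\lambda$ map each $T$-residue $R$ injectively into a left coset of $G_T$. For $T'\subset T$, we require that the $T'$-residues meeting $R$ be the nonempty preimages in $R$ of left cosets of $G_{T'}$. An $\{s\}$-residue is called a \emph{panel} of type $s$.
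\end{definition}

The map $\lambda$ may be infinite-to-one. Every subset of a partial building is again a partial building. We regard a $T$-residue as a subset of $G_T$.

An $\FF$-valued function on a subset of a product is \emph{split} if it is the restriction of a sum $\sum_sb_s$, where $b_s$ is independent of the $s$-th coordinate. For an empty product, only the zero function is split. The split functions on a $T$-residue $R$ form the span $\mathcal C(R)$ of the indicators of the panels in $R$ with type in $T$. For $u\colon R\to\FF$ put
$$\|u\|_R=q^{-|T|}\,\#\{z\in R: u(z)\ne0\}.$$

\begin{definition}
Fix numbers $\frac12=\theta_0>\theta_1>\dots>\theta_k>0$. Let $R'\subset R$ be residues of types $T'\subsetneq T$, and let $i=|T'|$. The pair $(R',R)$ is \emph{bad} if there is $u\in\mathcal C(R)$ such that
\begin{enumerate}
\item $\|u+u'\|_{R'}>\theta_i$ for all $u'\in\mathcal C(R')$;
\item $\|u\|_{R''}\le\theta_{i+1}$ for every residue $R''\supset R'$ of type $T''$ with $T'\subsetneq T''\subset T$.
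\end{enumerate}
A partial building is \emph{stable} if it has no bad pair.
\end{definition}

This hierarchy of thresholds is modeled on the arguments of Kaufman, Kazhdan and Lubotzky \cite{KKL} and of Evra and Kaufman \cite{EK} for high dimensional expanders.

Any partial building can be pruned in countably many rounds. In each round we remove simultaneously all $R'$ which occur in a bad pair $(R',R)$ of the current partial building, and we \emph{charge} the elements of $R'$ to the original residue that contains $R$ and has the same type. Residues are finite, so the set which survives all rounds is stable. The next lemma shows that little is removed.

\begin{lemma}\label{prune}
For every $\eps>0$ one can choose $\theta_1,\dots,\theta_k$ and $q>k/\theta_k$ so that, in any partial building, at most $\eps q^{|T|}$ elements are charged to each $T$-residue.
\end{lemma}

\begin{proof}
We use the theorem of Austin and Tao \cite{AT}, which extends that of R\"odl and Schacht \cite{RS}. It concerns a hereditary property of colorings of injective $i$-tuples by a finite palette. For each $\theta>0$ there are $t$ and $\beta>0$ with the following property. If all but a proportion less than $\beta$ of the $t$-element subsets of a large vertex set have the property, then the whole coloring acquires it after at most a proportion $\theta$ of the colors is changed.

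Being split is a hereditary property for the palette $\{0,1,\text{undefined}\}$. Hence, given $i$ and $\theta_i$, there are $t$ and $\beta>0$ such that the following holds for all large $q$.
\begin{quote}
$(*)$ Let $u$ be a function on a subset of $(\mathbb Z/q)^i$ which differs from every split function on that subset at more than $\theta_iq^i$ points. Then for a proportion at least $\beta$ of the injections $\phi\colon\{1,\dots,t\}\to\mathbb Z/q$, the partial function $u\circ\phi$ on injective $i$-tuples is not split.
\end{quote}
For $i=0$ this is trivially true with $t=\beta=1$. Put $\alpha=2^{-k}\eps\beta\,2^{-t^i}$, and choose $\theta_{i+1}<\theta_i$ so that
\begin{equation}\label{theta}
2^{k+1}t^i\theta_{i+1}<2^{-k}\alpha^{2^k}.
\end{equation}
After doing this for $i=0,\dots,k-1$, we take $q$ large.

Fix an original $T$-residue and a type $T'\subsetneq T$, with $i=|T'|$. Let $W\subset G_{T\setminus T'}$ be the set of $w$ for which the $T'$-residue in $G_{T'}\times\{w\}$ is removed and charged to this $T$-residue. It suffices to show that $W$ has density less than $2^{-k}\eps$. Suppose not. For $w\in W$, let $u_w$ be a function which shows that the pair is bad in the round when $w$ is removed.

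Choose $\phi$ at random. For a set $D$ of injective $i$-tuples, let $W_{\phi,D}$ consist of those $w\in W$ for which $x\mapsto u_w(\phi(x),w)$ has domain $D$ and is not split. By $(*)$, there is $D$ for which the expected density of $W_{\phi,D}$ is at least $\alpha$.

Choose $w,w'\in G_{T\setminus T'}$ uniformly and independently. For $\omega\subset T\setminus T'$, let $w^\omega$ agree with $w'$ on $\omega$ and with $w$ elsewhere. Apply the Cauchy-Schwarz inequality once in each coordinate, and then Jensen's inequality in $\phi$. It follows that all $w^\omega$ lie in $W_{\phi,D}$ with probability at least $\alpha^{2^k}$. By symmetry, with probability at least $2^{-k}\alpha^{2^k}$ this happens and $w$ is removed no later than any other $w^\omega$.

In that event, all the points $(\phi(x),w^\omega)$ with $x\in D$ belong to the domain of $u_w$. Write $u_w=\sum_{s\in T}b_s$. In the sum
$$\sum_\omega u_w(\phi(x),w^\omega),\qquad x\in D,$$
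the terms with $s\notin T'$ cancel in pairs, so the sum is split. Its term with $\omega=\emptyset$ is not split. Therefore $u_w(\phi(x),w^\omega)\neq0$ for some $x$ and some $\omega\ne\emptyset$.

On the other hand, fix $w\in W$, $x$ and $\omega\ne\emptyset$. For large $q$, the law of $(\phi(x),w^\omega)$ is at most twice the uniform law on the coset of $G_{T'\cup\omega}$ containing $G_{T'}\times\{w\}$. By condition (2), $u_w$ is nonzero at this point with probability at most $2\theta_{i+1}$. Summing over $x$ and $\omega$ contradicts \eqref{theta}.
\end{proof}

We next show that a stable partial building is still $k$-dimensional on a large scale.

\begin{lemma}\label{large}
Let $A$ be a nonempty stable partial building, with $q>k/\theta_k$. Let $\Phi_z\colon K\to\mathcal B$, $z\in A$, be continuous maps such that $\Phi_z=\Phi_{z'}$ on $K_s$ whenever $z,z'$ lie in a panel of type $s$. Suppose that $\Phi_z(K)$ lies in a neighborhood of $\lambda(z)K$ whose radius is independent of $z$. Then some $\Phi_z(K)$ is not contained in the $(k-1)$-skeleton of $\mathcal B$.
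\end{lemma}

\begin{proof}
We begin with a claim. Let $R\subset G_T$ be a $T$-residue, and let $\Sigma\subset G_T$ be the set of elements with at least one trivial coordinate. Then every $u\in\mathcal C(R)$ supported in $\Sigma$ is a sum of indicators of panels whose full cosets lie in $\Sigma$.

Indeed, suppose $u\ne0$. Among the residues $R'\subset R$ of type $T'\subset T$ with $\|u\|_{R'}>\theta_{|T'|}$, choose one with $|T'|$ maximal. Such residues exist, since single points of the support qualify. A coset which is not contained in $\Sigma$ meets $\Sigma$ with density at most $k/q<\theta_k$. So the coset of $R'$ lies in $\Sigma$, and in particular $T'\ne T$. By maximality, $u$ satisfies condition (2) for a bad pair. Hence condition (1) fails, and adding some $u'\in\mathcal C(R')$ strictly decreases the size of the support of $u$. The claim follows by induction.

Now suppose that the lemma is false. After a translation we may assume $1\in\lambda(A)$. Let $c$ be a nonzero $(k-1)$-cycle mod $2$ in the barycentric subdivision of $L$. Each of its simplices lies in some $K_s$, so $c=\sum_sc_s$ with $c_s$ a chain in $K_s$. Let $\hat c$ be the cone over $c$, and let $\xi\in K\subset\mathcal B$ be an interior point of a simplex of $\hat c$. Choose a singular cocycle $\zeta$ which generates $H^k(\mathcal B,\mathcal B\setminus\{\xi\};\FF)$.

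Let $h_z$ be the geodesic homotopy from $x\mapsto(\lambda(z),x)$ to $\Phi_z$. The value of $\zeta$ on the track of $c_s$ under $h_z$ depends only on the panel of type $s$ through $z$, and it vanishes when $|\lambda(z)|$ is large. Let $\mathcal P$ be the family of panels for which this value is $1$. Since $\Phi_z$ misses $\xi$, the homotopy formula for $\hat c$ gives
\begin{equation}\label{panels}
\sum_{p\in\mathcal P}1_p=1_{\{\lambda=1\}}\qquad\text{on }A.
\end{equation}

Define the level of a panel to be the largest length of an element of its full coset. The levels in $\mathcal P$ are positive and bounded. Let $l$ be the largest. For a panel in $\mathcal P$ of level $l$, the clique $T=T(\gamma)$ is the same for all $\gamma$ of length $l$ in its coset, and it contains the type of the panel. Assign the panel to the $T$-residue $R$ containing it.

Fix such a residue $R$. Write its coset as $\gamma_0G_T$ with $\gamma_0$ shortest, and use $\gamma_0$ to identify it with $G_T$. The elements outside $\Sigma$ have length $l$ and satisfy $T(\gamma)=T$, while those in $\Sigma$ are shorter. Let $u$ be the sum of the indicators of the panels assigned to $R$, and let $z\in R\setminus\Sigma$. The panels through $z$ of type $s\notin T$ have level $l+1$, so they are not in $\mathcal P$. Those of type $s\in T$ are assigned to $R$ if they are in $\mathcal P$. Hence $u(z)=0$ by \eqref{panels}. By the claim, $u$ is a sum of indicators of panels of level less than $l$.

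Make this replacement in every $R$. Each panel lies in finitely many residues, so we obtain a new family satisfying \eqref{panels} whose levels are all less than $l$. After finitely many steps the family is empty. This contradicts $1\in\lambda(A)$.
\end{proof}

Finally, we realize $\Lambda$ as a discrete group of hyperbolic isometries with a small chamber. For two-dimensional buildings, discrete realizations were found by Bourdon \cite{Bou} and Kapovich \cite{Ka2}. Our construction imitates the Fock space of a graph product of operator algebras \cite{CF}.

\begin{lemma}\label{embed}
There is $m\ge2$, depending only on $L$, with the following property. For all $q\ge2$ and $r>0$, the group $\Lambda$ acts faithfully, properly and isometrically on some $\HH^N$. Moreover, there are a totally geodesic $\HH^m\subset\HH^N$ and a continuous map $j\colon K\to\HH^m$ such that $G_s$ fixes $j(K_s)$ pointwise and $j(K)$ lies within distance $r$ of $o=j(\emptyset)$.
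\end{lemma}

\begin{proof}
Let $V$ have a basis consisting of two vectors $e_a,\tau_a$ for each pair $a=\{s,t\}$ of distinct non-adjacent vertices. Order each pair, and for small $\eta>0$ put
$$u_{a,s}=e_a+\eta\tau_a,\qquad u_{a,t}=-e_a+\eta\tau_a.$$
We define a symmetric bilinear form on $V$. Set $\langle e_a,e_a\rangle=1$, $\langle e_a,\tau_a\rangle=0$ and $\langle\tau_a,\tau_a\rangle=-1$. Let $a\ne b$. Since $L$ has no induced $4$-cycle, there are $s\in a$ and $s'\in b$ which are equal or non-adjacent. Choose one such pair, set $\langle u_{a,s},u_{b,s'}\rangle=-8\eta^2$, and set the other three products $\langle u_{a,\cdot},u_{b,\cdot}\rangle$ equal to zero. Then
$$\langle\tau_a,\tau_b\rangle=-2,\qquad\langle e_a,\tau_b\rangle=\pm2\eta,\qquad\langle e_a,e_b\rangle=\pm2\eta^2.$$
The Gram matrix of the $\tau_a$ is nondegenerate with exactly one negative eigenvalue. So for small $\eta$ the form is Lorentzian, and it defines $\HH^m$ with $m=\dim V-1$.

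Let $V_s$ be the span of the vectors $u_{a,s}$ with $a\ni s$. It is positive definite, and it is nonzero because $L$ is not a cone. By construction $V_s\perp V_t$ for adjacent $s,t$. If $a=\{s,t\}$ is a non-adjacent pair, then $u_{a,s}+u_{a,t}$ is timelike. Hence the subspaces $\HH^m\cap V_s^\perp$ and $\HH^m\cap V_t^\perp$ are at distance at least some $\delta>0$.

Let $p_s$ be the orthogonal projection of $V$ onto $V_s^\perp$, and let $o$ be one of the $\tau_a$. Send the vertex $T$ of $K$ to $(\prod_{s\in T}p_s)o$, extend linearly on simplices, and normalize. This defines $j$, and $j(K_s)\subset V_s^\perp$. Since $\langle o,u_{a,s}\rangle=O(\eta)$, we can fix $\eta$ so that $j(K)$ lies within distance $r$ of $o$.

Let $l_0$ be a large integer. Choose a finite quotient $\gamma\mapsto\bar\gamma\in\bar\Lambda$ which is injective on the elements of length at most $l_0$. Let $\varrho_s$ be the endomorphism of $\Lambda$ which kills $G_s$ and fixes the other factors. Let $\Omega_s$ be the set $\bar\Lambda$ with the action $\gamma\cdot x=\bar\gamma\,x\,\overline{\varrho_s(\gamma)}^{-1}$. The point $1\in\Omega_s$ is fixed by $G_t$ for $t\ne s$. It is moved by every reduced word of length at most $l_0$ which contains a letter of type $s$.

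Form the orthogonal sum
$$\widehat V=V\oplus\bigoplus_{s\in I}V_s\otimes\mathbb R^{\Omega_s\setminus\{1\}},$$
and identify $V_s\subset V$ with $V_s\otimes1$. Then $\widehat V$ is a Lorentzian space containing each $V_s\otimes\mathbb R^{\Omega_s}$. Let $G_t$ act trivially on $V\cap V_t^\perp$. Let it act by permutations on $V_t\otimes\mathbb R^{\Omega_t}$, and on $V_s\otimes\mathbb R^{\Omega_s\setminus\{1\}}$ for $s\ne t$. If $s,t$ are adjacent, then $G_t$ fixes $V_s$, so it acts by permutations on all of $V_s\otimes\mathbb R^{\Omega_s}$. It follows that the actions of $G_s$ and $G_t$ commute. We obtain an action of $\Lambda$ on the hyperbolic space $\HH^N$ of $\widehat V$.

Let $\gamma=h_l\cdots h_1$ be reduced, with $h_i\in G_{s_i}$ and $l\le l_0$. Put $x_0=o$ and $x_i=p_{s_i}x_{i-1}$. By induction,
$$\gamma o=x_l+\sum_{i=1}^l(x_{i-1}-x_i)\otimes(h_l\cdots h_i\cdot1),$$
and the terms of the sum are orthogonal to $V$. Let $d_i$ be the hyperbolic distance between the normalizations of $x_{i-1}$ and $x_i$. Then
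$$\cosh d(o,\gamma o)=-\langle o,x_l\rangle\ge\sqrt{-\langle x_l,x_l\rangle}=\prod_{i=1}^l\cosh d_i.$$
Among any $k+1$ consecutive letters of a reduced word, two have distinct non-adjacent types. So one of the corresponding $d_i$ is at least $\delta/k$. This gives $d(o,\gamma o)\ge c|\gamma|-C$ for $|\gamma|\le l_0$, with $c>0$ and $C$ independent of $l_0$. Also, each letter moves $o$ by at most $2r$.

For $l_0$ large, the local-to-global principle for quasigeodesics \cite[Chapter 3]{CDP} gives a bound of the same form for all $\gamma$, with constants independent of $l_0$ and $N$. Thus the action is proper, and elements of length greater than $l_0$ move $o$. The remaining nontrivial elements move some $V_s$, so the action is faithful.
\end{proof}

\section{On incomplete hyperbolic manifolds}

From now on $H=\HH^{n+1}$, and $G$ is its isometry group. Let $\Gamma$ be a countable torsion-free group, and let $\rho\colon\Gamma\to G$ be any homomorphism.

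\begin{definition}
A \emph{$\Gamma$-manifold} is a second countable Hausdorff manifold $Y$ with a properly discontinuous action of $\Gamma$ and an equivariant local diffeomorphism $\pi\colon Y\to H$. It carries the pulled back metric, and it need not be connected or complete. For an invariant set $U\subset Y$, we write $|U|$ for the volume of $U/\Gamma$.

A \emph{cut-off function of slope $a$} is an invariant locally Lipschitz function $f\colon Y\to[0,1]$ with $|\nabla f|\le a\sqrt n$, such that the exponential map is defined on a ball of fixed positive radius at all points where $f>0$.
\end{definition}

We give the frame bundle of $Y$ the product of the volume and the invariant probability measure on the fibers. It is the lift of a Haar measure on $G$. The bundles of tangent $m$-planes are normalized in the same way.

\begin{lemma}\label{morrey}
Let $f$ be a cut-off function of slope $a$, let $2\le m\le n$, and let $r>0$. Consider pairs $(y,\Pi)$, where $f(y)=1$ and $\Pi\subset T_yY$ is an $m$-plane. Call a pair \emph{$r$-good} if $\exp_y$ is defined on the closed $r$-ball of $\Pi$ and maps it into $\{f>\frac12\}$. The remaining pairs have measure, modulo $\Gamma$, at most
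$$C_m\,(are^r)^{2m}\,|\{0<f<1\}|.$$
\end{lemma}

\begin{proof}
If a pair is not $r$-good, there is a first radius $r'\le r$ at which $f\circ\exp_y$ takes the value $\frac12$. The exponential map is defined up to this radius, by the last condition on $f$. Morrey's inequality on the Euclidean $r'$-ball of $\Pi$ gives
$$1\le C_mr^me^{2mr}\int_{|\xi|\le r'}|\nabla^\top f|^{2m}(\exp_y\xi)\,d\xi,$$
where $\nabla^\top$ is the gradient along the totally geodesic disk.

Integrate this inequality over the frames whose first $m$ vectors span such a plane. For fixed $\xi\in\mathbb R^m$, parallel transport along the geodesic with initial vector $\xi$ is injective and measure preserving on the frames where it is defined. The average of $|\nabla^\top f|^{2m}$ over all $m$-planes at a point is at most $C_mn^{-m}|\nabla f|^{2m}\le C_ma^{2m}$. It vanishes almost everywhere outside $\{0<f<1\}$. The lemma follows.
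\end{proof}

\begin{proposition}\label{gap}
Given $d$ and $a,\delta>0$, the following holds for all sufficiently large $n$. If $\cd\Gamma\le d$, then every cut-off function $f$ of slope $a$ on a $\Gamma$-manifold satisfies
$$|\{f=1\}|\le\delta\,|\{f>0\}|.$$
\end{proposition}

\begin{proof}
We first fix the constants. Take $k=d+4$, and let $L$ and $m$ be as in Section 2. Let $\eps$ be $\delta/3$ divided by the number of cliques, and choose the $\theta_i$ and $q$ by Lemma \ref{prune}. Choose $r$ with $C_m(are^r)^{2m}\le\delta/3$, and then $N$ and $j$ by Lemma \ref{embed}. For $n\ge N$ we regard $\Lambda$ as a discrete subgroup of $G$.

Let $U=\{f>0\}$, and suppose that $|U|<\infty$ and $|\{f=1\}|>\delta|U|$. A frame of $Y$ is a pair $z=(g,y)\in G\times Y$ with $go=\pi y$. It determines an $m$-plane at $y$, tangent to $g\HH^m$. By Lemma \ref{morrey}, the frames with $f(y)=1$ whose planes are $r$-good have measure greater than $2\delta|U|/3$. For such a frame, $g\circ j$ has a unique lift $j_z\colon K\to U$ with $j_z(\emptyset)=y$. Choose a cocompact invariant set $Y_0\subset Y$ so large that the set $A$ of these frames with $j_z(K)\subset Y_0$ has measure greater than $\delta|U|/3$.

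For a clique $T$, let
$$\mathcal F_T=\{(g,y)\in G\times U:\ g\,j(T)=\pi y\}.$$
Since $G$ is unimodular, $\mathcal F_T/\Gamma$ has measure $|U|$, and right multiplication by $G_T$ is a free measure preserving action on it. By uniqueness of lifts, $z\mapsto(g,j_z(T))$ is a measure preserving injection of $A$ into $\mathcal F_T$. Define the $T$-residues of $A$ to be the nonempty preimages of the $G_T$-orbits.

Two frames in the same $T$-residue whose first coordinates differ by an element of $G_{T'}$, $T'\subset T$, give the same lift of the edge from $T$ to $T'$. The same holds for two frames in the same $T'$-residue. Hence the part of $A$ over a coset $g_0\Lambda$ is a partial building, with $\lambda(g,y)=g_0^{-1}g$. In the same way, $j_z=j_{z'}$ on $K_s$ when $z,z'$ lie in a panel of type $s$.

Prune all of these partial buildings. The procedure is Borel and $\Gamma$-invariant. By Lemma \ref{prune}, the elements charged to $T$-residues fill a proportion at most $\eps$ of each $G_T$-orbit in $\mathcal F_T$. So they have measure at most $\eps|U|$, and the total measure removed is at most $\delta|U|/3$. Therefore a nonempty stable partial building $A'$ survives over some coset $g_0\Lambda$.

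By Eilenberg and Ganea \cite{EG}, $\Gamma$ acts freely on a contractible simplicial complex $X$ of dimension at most $\max(d,3)<k$. Choose continuous $\Gamma$-equivariant maps $\phi\colon Y\to X$ and $\psi\colon X\to H$. Then $\psi\circ\phi$ is at bounded distance from $\pi$ on $Y_0$. Since $\Lambda$ acts properly on $H$ and $\mathcal B$ is $\mathrm{CAT}(0)$, there is a continuous $\Lambda$-equivariant map $\varpi\colon H\to\mathcal B$. By simplicial approximation, $\varpi\circ g_0^{-1}\circ\psi$ is at bounded distance from a continuous map $\Psi$ of $X$ into the $(k-1)$-skeleton of $\mathcal B$.

For $z\in A'$ put $\Phi_z=\Psi\circ\phi\circ j_z$. The set $g_0^{-1}\psi\phi j_z(K)$ lies within a uniformly bounded distance of $\lambda(z)o$. So $\Phi_z(K)$ lies within a uniformly bounded distance of $\lambda(z)K$. These maps contradict Lemma \ref{large}.
\end{proof}

\section{Proof of Theorem \ref{main}}

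The conclusions of the theorem pass from a finite cover of $M$ to $M$. So we may assume that $\rho$ factors through a quotient $\Gamma$ of $\pi_1(M)$ with $\cd\Gamma\le d$. Let $\widehat M$ be the corresponding regular cover. The developing map is defined on $\widehat M$, and our main task is to show that it is injective there. Throughout, $n$ is large in terms of $d$.

Let $\kappa_x$ be the heat kernel measure of $H$ centered at $x$ at time $1/n$, and write $Pf(x)=\int f\,d\kappa_x$. We need three standard estimates:
\begin{gather}
|\nabla Pf|\le\sqrt n\quad\text{if }0\le f\le1,\label{h1}\\
\int\cosh^b d(x,v)\,d\kappa_x(v)\le e^{b+b^2}\quad\text{if }b\ge1,\label{h2}\\
\kappa_x\{v:d(x,v)\ge1\}\to1\quad\text{as }n\to\infty.\label{h3}
\end{gather}
The first is the reverse local Poincar\'e inequality for $\mathrm{Ric}=-n$ \cite[Section 4.7]{BGL}. The second follows from $\Delta\cosh^bd(x,\cdot)\le b(n+b)\cosh^bd(x,\cdot)$. The third follows by comparison with the Euclidean radial process, whose square is concentrated near $2$ at time $1/n$.

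Let $Y$ be a $\Gamma$-manifold. Two points of $Y$ are \emph{adjacent} if they are joined by a geodesic segment in $Y$. A point $y$ is adjacent to at most one point over each $v\in H$. We denote that point by $\sigma_y(v)$ when it exists. A \emph{section} will mean a Borel right inverse of $\pi$ defined on a Borel subset of $H$; for example, $\sigma_y$ is a section. For sections $\sigma,\sigma'$ and $x\in H$, put
\begin{align*}
e_x(\sigma)&=1-(\kappa_x\times\kappa_x)\{(v,v'):\ \sigma(v),\sigma(v')\text{ are defined and adjacent}\},\\
d_x(\sigma,\sigma')&=1-\kappa_x\{v:\ \sigma(v),\sigma'(v)\text{ are defined and equal}\}.
\end{align*}
The function $d_x$ satisfies the triangle inequality. By \eqref{h1}, both quantities are $2\sqrt n$-Lipschitz in $x$. Define the \emph{defect} of $Y$ by
$$D(Y)=\int_{Y/\Gamma}\int_He_x(\sigma_y)\,d\kappa_{\pi y}(x)\,dy.$$
We say that the triangle $(y;v,v')$ \emph{lifts} if $\sigma_y(v)$ and $\sigma_y(v')$ are defined and adjacent. Thus $D(Y)$ is the measure of the triangles which do not lift, with respect to a positive continuous density.

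We now construct a $\Gamma$-manifold from $M$. Cover $M$ by finitely many small open sets whose closures are round balls in conformal charts. Their lifts to $\widehat M$ will be called \emph{balls}. The intersection of two round balls in $\Sph^n$ is connected. So if two balls $B,B'$ meet, their local inverses of $\dev$ agree on $\dev B\cap\dev B'$.

In the hyperboloid model, write the half-space of $H$ with ideal boundary $\dev B$ as $\{\langle x,\nu_B\rangle>0\}$, with $\nu_B$ a unit vector. Put
$$U_B=\{x\in H:\langle x,\nu_B\rangle>1\}.$$
Let $E$ be the disjoint union of the sets $U_B$, with $U_B$ and $U_{B'}$ glued along their whole intersection whenever $B\cap B'\ne\emptyset$. This identification is transitive. Indeed, if $x$ lies in three of these sets, then the three round balls contain closed hemispheres as seen from $x$, so they have a common point. Thus $E$ is a connected $\Gamma$-manifold, with natural sections $\sigma_B\colon U_B\to E$.

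\begin{lemma}\label{end}
We have $D(E)<\infty$. Moreover, $e_x(\sigma_B)<\frac1{100}$ for every ball $B$ and every $x\in U_B$.
\end{lemma}

\begin{proof}
Fix $B$ and a point $o\in H$. Each ideal point of $U_B$ lies in the open set $\dev B'$ for some ball $B'$ meeting $B$. By compactness, there is $C$ such that for every $x\in U_B$, one of these sets $U_{B'}$ contains the metric ball of radius $d(x,o)-C$ about $x$. Triangles at $\sigma_B(x)$ which lie in this metric ball lift. By \eqref{h2}, the triangles at $\sigma_B(x)$ which do not lift have probability $O(e^{-(n+1)d(x,o)})$. This is integrable over $H$. Since there are finitely many orbits of balls, $D(E)<\infty$.

For the second statement, it suffices to show that the segment $[v,v']$ lies in $U_B$ with probability tending to $1$ as $n\to\infty$, uniformly in $x\in U_B$. Write $v=x\cosh r+\vartheta\sinh r$ with $\vartheta\in T_xH$ a unit vector, and write $v'$ likewise. By \eqref{h3} and concentration on the sphere, the following holds with probability tending to $1$. We have $r,r'\ge1$ and $|\langle\vartheta,\vartheta'\rangle|\le\frac1{100}$, and both $|\langle\vartheta,\nu_B\rangle|$ and $|\langle\vartheta',\nu_B\rangle|$ are at most $\frac1{100}\langle x,\nu_B\rangle$. Here we use that the part of $\nu_B$ tangent to $H$ at $x$ has length at most $\sqrt2\langle x,\nu_B\rangle$.

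A point of $[v,v']$ has the form $(x+\xi)/\sqrt{1-|\xi|^2}$, where $\xi$ is a convex combination of $\vartheta\tanh r$ and $\vartheta'\tanh r'$. In the above event $|\xi|^2>\frac14$. So the product of this point with $\nu_B$ exceeds $\langle x,\nu_B\rangle>1$.
\end{proof}

We say that a $\Gamma$-manifold \emph{contains $E$} if $E$ embeds in it as an open subset, compatibly with $\pi$ and $\Gamma$. The next lemma is the filling step.

\begin{lemma}\label{fill}
If $Y$ contains $E$ and $D(Y)<\infty$, then there is a $\Gamma$-manifold $Y'$ containing $E$ with $D(Y')\le\frac12D(Y)$.
\end{lemma}

\begin{proof}
Suppose two sections $\sigma,\sigma'$ of $Y$ are defined and equal at $v$, but not at $v'$. Then at most one of them takes $(v,v')$ to an adjacent pair. Hence
$$d_x(\sigma,\sigma')\bigl(1-d_x(\sigma,\sigma')\bigr)\le e_x(\sigma)+e_x(\sigma').$$
Among sections with $e_x<\frac1{20}$, it follows that $d_x$ is either less than $\frac18$ or greater than $\frac78$. So $d_x<\frac12$ is an equivalence relation on them. Let $Z$ be the set of pairs $(x,[\sigma])$, where $[\sigma]$ is an equivalence class at $x$. Put $\pi(x,[\sigma])=x$ and
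$$e(x,[\sigma])=\inf_{\sigma'\in[\sigma]}e_x(\sigma').$$

We check that $Z$ is a $\Gamma$-manifold. Each section $\sigma$ gives a chart $x\mapsto(x,[\sigma])$ on the open set $\{x:e_x(\sigma)<\frac1{20}\}$. Since $d_x$ is continuous in $x$, two charts agree on an open and closed subset of their common domain. So $Z$ is a Hausdorff manifold. Countably many charts suffice, because the space of sections is separable for convergence in measure.

To see that the action is proper, take two points of $Z$, represented by $\sigma$ and $\sigma'$. Choose chart neighborhoods $O,O'$ of these points and a compact set $C\subset Y$, so that $\sigma$ takes values in $C$ with $\kappa_x$-probability greater than $\frac34$ for $x\in\pi O$, and likewise $\sigma'$ for $x\in\pi O'$. If $\gamma O$ meets $O'$, then $\gamma\sigma\gamma^{-1}$ and $\sigma'$ agree with probability greater than $\frac78$ at a common center. So $\gamma C$ meets $C$, which happens for only finitely many $\gamma$.

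By \eqref{h1} we have $|\nabla e|\le2\sqrt n$. Moreover, each point with $e\le\frac1{25}$ lies in a chart which contains the ball of radius $1/(400\sqrt n)$ about it.

Next we estimate the volume of $Z_1=\{\frac1{200}<e<\frac1{25}\}$. For $z\in Z_1$ over $x$, let $Y_z$ be the set of $y\in Y$ with $d_x(\sigma_y,\sigma)<\frac25$ for some representative $\sigma$ of $z$. For distinct points $z$ over $x$, these sets are disjoint by the triangle inequality. Each $y\in Y_z$ satisfies $e_x(\sigma_y)\ge\frac1{200}$, since otherwise $\sigma_y$ would represent $z$ and $e(z)<\frac1{200}$. Also,
$$\int d_x(\sigma_{\sigma(v)},\sigma)\,d\kappa_x(v)=e_x(\sigma)<\tfrac1{20},$$
where the integrand is $1$ if $\sigma(v)$ is undefined. So $\sigma(v)\in Y_z$ with probability at least $\frac78$. Integrating over $z\in Z_1/\Gamma$ and using the symmetry of the heat kernel, we obtain
\begin{equation}\label{layer}
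\tfrac78\cdot\tfrac1{200}\,|Z_1|\le D(Y).
\end{equation}

Let $Z_0=\{\frac1{100}\le e\le\frac1{50}\}$. A piecewise linear function of $e$ gives a cut-off function of slope $400$ which is $1$ on $Z_0$ and vanishes outside $Z_1$. By Proposition \ref{gap} and \eqref{layer}, for any given $\delta>0$ and all large $n$,
\begin{equation}\label{thin}
|Z_0|\le250\,\delta\,D(Y).
\end{equation}

Put $Y'=\{e<\frac1{50}\}$. Let $f$ be the cut-off function of slope $200$ on $Z$ which is $1$ on $\{e\le\frac1{100}\}$, vanishes outside $Y'$, and is linear in $e$ in between. The points of $Y'$ with $f<1$ contribute at most $|Z_0|$ to $D(Y')$. Now let $f(y)=1$, and consider a random triangle $(y;v,v')$. Let $\Pi$ be its tangent plane at $y$, and let $r$ be the larger of $d(\pi y,v)$ and $d(\pi y,v')$. The triangle lifts in $Y'$ if $(y,\Pi)$ is $r$-good. By rotation invariance, $\Pi$ is uniformly distributed and independent of $r$. By \eqref{h2}, the expectation of $(re^r)^4$ is bounded independently of $n$. Lemma \ref{morrey} with $m=2$ therefore gives $D(Y')\le C|Z_0|$, with $C$ an absolute constant. We fix $\delta=1/(500C)$ in \eqref{thin}, and obtain $D(Y')\le\frac12D(Y)$.

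Finally, by Lemma \ref{end}, the rule $\sigma_B(x)\mapsto(x,[\sigma_B])$ takes values in $Y'$. Let $x\in U_B\cap U_{B'}$. If $B$ meets $B'$, then $d_x(\sigma_B,\sigma_{B'})\le\frac1{50}$, and otherwise $d_x(\sigma_B,\sigma_{B'})=1$. So this rule is a well defined embedding of $E$ in $Y'$.
\end{proof}

\begin{lemma}\label{inj}
The map $\dev\colon\widehat M\to\Sph^n$ is injective.
\end{lemma}

\begin{proof}
If two distinct points have the same image, then balls $B,B'$ containing them are disjoint, while $U_B$ and $U_{B'}$ intersect. So $\pi\colon E\to H$ is not injective. Since $E$ is connected, there is a chain $y_0,\dots,y_l$ of successively adjacent points in $E$ with $y_0\ne y_l$ and $\pi y_0=\pi y_l$. These properties persist when $\pi y_0,\dots,\pi y_{l-1}$ vary independently in small metric balls and the chain is moved accordingly.

Let $Y$ contain $E$, and let $v$ range over a fixed metric ball of $H$. If all the triangles $(y_i;\pi y_{i+1},v)$ lifted in $Y$, then the points $\sigma_{y_i}(v)$ would coincide. Their common value would be adjacent to both $y_0$ and $y_l$, which is impossible. So one of these $l$ triangles does not lift. Integrating over the chains and over $v$ gives $D(Y)\ge c$, with $c>0$ independent of $Y$. This contradicts Lemmas \ref{end} and \ref{fill}.
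\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{inj}, $\Gamma$ is a discrete subgroup of $G$, and $M=\Omega_0/\Gamma$ for an invariant domain $\Omega_0\subset\Omega(\Gamma)$. We first show that the bottom $\lambda_0$ of the spectrum of $H/\Gamma$ satisfies
\begin{equation}\label{spec}
\lambda_0>2n.
\end{equation}

Let $\alpha=10^{-5}$, and let $A\subset H/\Gamma$ have finite volume. Apply Proposition \ref{gap} with $Y=H$, $a=1/\alpha$ and $\delta=\alpha^2$ to a piecewise linear function of $P1_A$. We get
$$|\{P1_A\ge2\alpha\}|\le\alpha^2|\{P1_A>\alpha\}|\le\alpha|A|.$$
Hence $\|P1_A\|_2^2\le\eta^2|A|$, where $\eta=\sqrt{3\alpha}$. Let $f\ge0$ be in $L^2(H/\Gamma)$, and put $A_t=\{f>t\}$. For $s<t$, the product $\langle P1_{A_s},P1_{A_t}\rangle$ is at most $|A_t|$, and it is also at most $\eta^2|A_s|$. Use the first bound for $s<\eta t$ and the second otherwise. Then
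$$\|Pf\|_2^2\le2\int_0^\infty\eta t\,|A_t|\,dt+2\int_0^\infty\frac s\eta\,\eta^2|A_s|\,ds=2\eta\|f\|_2^2.$$
So $e^{-2\lambda_0/n}\le2\eta<e^{-4}$, which is \eqref{spec}.

If $\Omega_0=\Sph^n$, there is nothing more to prove. The complement of $\Omega_0$ is not a single point, since then $\cd\Gamma=n>d$. Otherwise, let $C$ be the closed $1$-neighborhood of the convex hull of $\Sph^n\setminus\Omega_0$. The nearest point retraction identifies $(H\setminus C)/\Gamma$ with $M\times(0,\infty)$, and this is an end of infinite volume.

By Li and Wang \cite{LiW}, a complete $(n+1)$-manifold with $\mathrm{Ric}\ge-n$ and $\lambda_0>n-1$ has only one end of infinite volume. So $C/\Gamma$ has finite volume. It follows that $C$ has no ideal point in $\Omega(\Gamma)$, that is, $\Omega_0=\Omega(\Gamma)$. It also follows that $\Gamma$ is geometrically finite \cite{Bow}. Compactness of $\Omega(\Gamma)/\Gamma$ excludes cusps of rank less than $n$, and $\cd\Gamma<n$ excludes cusps of rank $n$. Hence $\Gamma$ is convex cocompact.

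Let $h$ be the Hausdorff dimension of the limit set. By Sullivan \cite{Su1,Su2}, either $h\le n/2$ or $\lambda_0=h(n-h)$. By \eqref{spec}, $h<n-2$ in both cases. The complement of a compact set of dimension less than $n-2$ in $\Sph^n$ is simply connected. So $\widehat M=\widetilde M$ and $\Gamma=\pi_1(M)$, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{second}}

We may assume that $n_0(d)\ge2\max(d,3)+2$. By Theorem \ref{main}, $\Gamma$ is convex cocompact, so it is word hyperbolic. This proves (1). Moreover, $M$ is the boundary of the compact aspherical manifold
$$W=(H\cup\Omega(\Gamma))/\Gamma,$$
and the inclusion $M\subset W$ induces an isomorphism of fundamental groups. If $n$ is even, then $\chi(M)=2\chi(W)=2\chi(\Gamma)$. Together with \eqref{GBC}, this gives (3).

For (2), fix a finite classifying complex $X$ for $\Gamma$ of dimension at most $\max(d,3)$ \cite{Wa1}. The Whitehead group of a torsion-free hyperbolic group vanishes \cite{BaLR}. So the homotopy equivalence $X\to W$ is simple, and $W$ is a thickening of $X$ in the sense of Wall. Thickenings of dimension at least $2\dim X+3$ are determined up to diffeomorphism by their stable tangent bundles \cite{Wa2}.

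The tangent bundle of $W$ is classified by the map $X\to BG\simeq BO(n+1)$ induced by $\rho$. Its homotopy class depends only on the path component of $\rho$ in $\operatorname{Hom}(\Gamma,G)$. This space is semialgebraic, so it has finitely many path components. Hence there are finitely many possibilities for $W$, and therefore for $M$.

If $\Gamma$ is free, we take $X$ to be a wedge of circles. Every stable bundle over $X$ is realized by a ball with $1$-handles attached. So $W$ is such a handlebody, and its boundary $M$ is a connected sum of $\Sph^{n-1}$-bundles over the circle. \qed

\begin{thebibliography}{CQY2}

\bibitem[AT]{AT} T. Austin and T. Tao, \emph{Testability and repair of hereditary hypergraph properties}, Random Structures Algorithms \textbf{36} (2010), 373--463.

\bibitem[BGL]{BGL} D. Bakry, I. Gentil, and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

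\bibitem[BaLR]{BaLR} A. Bartels, W. L\"uck, and H. Reich, \emph{The $K$-theoretic Farrell-Jones conjecture for hyperbolic groups}, Invent. Math. \textbf{172} (2008), 29--70.

\bibitem[BLR]{BLR} M. Blum, M. Luby, and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993), 549--595.

\bibitem[Bou]{Bou} M. Bourdon, \emph{Sur la dimension de Hausdorff de l'ensemble limite d'une famille de sous-groupes convexes co-compacts}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{325} (1997), 1097--1100.

\bibitem[Bow]{Bow} B. H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993), 245--317.

\bibitem[Bo]{Bo} L. Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. \textbf{164} (2015), 569--615.

\bibitem[Br]{Br} T. P. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. \textbf{347} (1995), 3671--3742.

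\bibitem[BGP]{BGP} T. Branson, P. Gilkey, and J. Pohjanpelto, \emph{Invariants of locally conformally flat manifolds}, Trans. Amer. Math. Soc. \textbf{347} (1995), 939--953.

\bibitem[CF]{CF} M. Caspers and P. Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. \textbf{11} (2017), 367--411.

\bibitem[CQY1]{CQY1} S.-Y. A. Chang, J. Qing, and P. Yang, \emph{On the Chern-Gauss-Bonnet integral for conformal metrics on $\mathbb R^4$}, Duke Math. J. \textbf{103} (2000), 523--544.

\bibitem[CQY2]{CQY2} S.-Y. A. Chang, J. Qing, and P. Yang, \emph{Compactification of a class of conformally flat 4-manifold}, Invent. Math. \textbf{142} (2000), 65--93.

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant, and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math., vol. 1441, Springer, 1990.

\bibitem[Da]{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

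\bibitem[DM]{DM} I. Dinur and R. Meshulam, \emph{Near coverings and cosystolic expansion}, Arch. Math. (Basel) \textbf{118} (2022), 549--561.

\bibitem[EG]{EG} S. Eilenberg and T. Ganea, \emph{On the Lusternik-Schnirelmann category of abstract groups}, Ann. of Math. (2) \textbf{65} (1957), 517--518.

\bibitem[EK]{EK} S. Evra and T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, Proc. 48th ACM Symposium on Theory of Computing, 2016, 36--48.

\bibitem[Go]{Go} W. M. Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds}, Trans. Amer. Math. Soc. \textbf{278} (1983), 573--583.

\bibitem[Gr]{Gr} E. R. Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem[JS]{JS} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. \textbf{78} (2003), 555--583.

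\bibitem[Kam]{Kam} Y. Kamishima, \emph{Conformally flat manifolds whose development maps are not surjective. I}, Trans. Amer. Math. Soc. \textbf{294} (1986), 607--623.

\bibitem[Ka1]{Ka1} M. Kapovich, \emph{Conformally flat metrics on 4-manifolds}, J. Differential Geom. \textbf{66} (2004), 289--301.

\bibitem[Ka2]{Ka2} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005), 1915--1951.

\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan, and A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. \textbf{26} (2016), 250--287.

\bibitem[Ku]{Ku} N. H. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. (2) \textbf{50} (1949), 916--924.

\bibitem[KP]{KP} R. S. Kulkarni and U. Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. \textbf{216} (1994), 89--129.

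\bibitem[LiW]{LiW} P. Li and J. Wang, \emph{Complete manifolds with positive spectrum}, J. Differential Geom. \textbf{58} (2001), 501--534.

\bibitem[LW]{LW} Z. Lu and Y. Wang, \emph{On locally conformally flat manifolds with finite total $Q$-curvature}, arXiv preprint, 2015.

\bibitem[PS]{PS} R. S. Phillips and P. Sarnak, \emph{The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups}, Acta Math. \textbf{155} (1985), 173--241.

\bibitem[RS]{RS} V. R\"odl and M. Schacht, \emph{Generalizations of the removal lemma}, Combinatorica \textbf{29} (2009), 467--501.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. \textbf{92} (1988), 47--71.

\bibitem[Su1]{Su1} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{50} (1979), 171--202.

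\bibitem[Su2]{Su2} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

\bibitem[Wa1]{Wa1} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. (2) \textbf{81} (1965), 56--69.

\bibitem[Wa2]{Wa2} C. T. C. Wall, \emph{Classification problems in differential topology. IV. Thickenings}, Topology \textbf{5} (1966), 73--94.

\end{thebibliography}
\end{document}
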